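\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\p}{\partial}
\newcommand{\R}{\mathbf{R}}
\newcommand{\dv}{\operatorname{div}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}
\title[Bow Shocks with Sonic Lines]
{Global Existence of Bow Shocks with Sonic Lines in Two--Dimensional Steady Potential Flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For steady plane potential flow of a polytropic gas, and for every upstream Mach number larger than one, we construct convex blunt bodies together with global flows past them that contain a detached shock, a bounded subsonic region, smooth sonic lines, and a supersonic region beyond. Three flow patterns are obtained: (i) a bow shock that tends at infinity to any given weak supersonic oblique shock; (ii) a bow shock that decays to a Mach wave; (iii) a bow shock ahead of a bounded body. In the earlier existence theorems known to us, the flow behind a detached shock is subsonic everywhere and the body is an infinite wedge.

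These flows solve a free boundary problem for a quasi-linear system that changes type behind the free boundary. Near the nose the shock-front is replaced by the shock polar, and the maximum principle shows that the hodograph map is invertible. Downstream the flow is obtained from a Cauchy problem on a slowly turning shock-front. The two parts are joined exactly by solving a Cousin problem along the polar.
\end{abstract}

\maketitle

\section{Introduction}

In a recent study of supersonic flow onto blunt bodies, V. Elling describes the state of the subject as follows \cite[\S1]{El}:
\begin{quote}
``Behind detached shocks flow is always subsonic at some point of the body, but often supersonic near infinity, separated by shocks or sonic transitions that pose some interesting technical challenges. But even for purely subsonic post-shock region there are few rigorous proofs.''
\end{quote}
We prove that global flows with such a sonic transition exist. For the potential flow system, with any adiabatic exponent $\gamma>1$ and any uniform supersonic stream, we obtain the following patterns.
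\begin{itemize}
\item[(i)] A convex shock stands ahead of a smooth convex body that opens at any given positive angle below the sonic angle. The gas is subsonic near the nose, passes smoothly through a sonic line on each side of the body, and is supersonic beyond.
\item[(ii)] The same picture holds with opening angle zero. The shock then decays to a Mach wave and the gas returns to the upstream state at infinity.
\item[(iii)] A detached shock with sonic lines stands ahead of a bounded convex body, and the flow is defined in the whole exterior of the body.
\end{itemize}
The body is constructed together with the flow, as in \cite{El}. We do not solve the problem for an arbitrary given nose, and we do not treat the complete Euler system.

Flows with detached shocks have been computed since the 1940s. The hodograph formulation, in which the shock polar carries an oblique derivative condition, is classical; see \cite{Bu,Gu}. P. Garabedian \cite{Ga} introduced the method of prescribing an analytic shock, solving a Cauchy problem in the complex domain, and reading off the body. This gives solutions near the shock, but no proof that they reach a body or extend to infinity.

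For shocks attached to a wedge there is a large rigorous theory. We mention Y. Zhang \cite{Zh} and D. Hu, A. Qu \cite{HQ} for supersonic downstream flow, G.-Q. Chen, J. Chen, M. Feldman \cite{CCF} for subsonic downstream flow, and G. Lai \cite{La} for sonic shocks. Q. Li and M. Qian \cite{LQ} reconstruct a wedge from a prescribed leading shock.

For detached shocks much less is known. J. Chen, C. Christoforou and K. Jegdi\'c \cite{CCJ} treated a sharp wedge in a bounded domain. M. Bae and W. Xiang \cite{BX} obtained global flows past given blunt wedges at large Mach number, with the strong shock at infinity. The closest work is \cite{El}, where strictly convex blunt wedges with a weak transonic shock at infinity are constructed for every Mach number, by a hodograph method. All three papers concern potential flow that is subsonic everywhere behind the shock. To our knowledge, no global flow with a detached shock and a sonic line has been shown to exist before, and no supersonic flow past a bounded blunt body.

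One step of our proof is related to an idea of B. Fang, L. Liu and H. Yuan \cite{FLY}, who used it to prove uniqueness of piecewise constant flows. In the plane of pressure and flow angle the unknown shock-front lies on a known curve, the shock polar. Hence, at an extremum on the shock, the vanishing of a tangential derivative forces a transversal derivative to vanish too, against the boundary point lemma. This yields information that is independent of the free boundary and needs no smallness. We use a similar argument, with dependent and independent variables exchanged. It shows that a stream function defined next to the polar has no critical points, so it gives a true subsonic flow with a convex shock.

The main new step is the passage through the sonic line. If a shock turns slowly on a logarithmic scale, the flow behind it can be found by the Cauchy--Kovalevskaya theorem, whatever its type. This requires the shock to be holomorphic in a wide complex region, and the shock produced by an elliptic boundary value problem has no reason to be so. We let the subsonic hodograph domain end in a thin channel along the polar. There solutions correspond to holomorphic functions with no loss of domain, as in the work of I. N. Vekua \cite{Ve} and H. Lewy \cite{Le}. The part of the solution that cannot be continued downstream is split off by a Cousin decomposition and removed by a Neumann series.

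In \S2 we recall the shock polar and state Theorems \ref{thmA} and \ref{thmB}. The downstream flow is constructed in \S3, and the flow near the nose in \S4. The theorems are proved in \S5.

\section{Shock Polar, Physical Problems and Main Results}

\subsection{The Potential Flow System and the Shock Polar}

Let $u+iv=qe^{i\theta}$ be the velocity, $\rho$ the density, $c=\rho^{(\gamma-1)/2}$ the sonic speed and $M=q/c$. The equations are
\begin{equation}\label{pot}
\p_x(\rho u)+\p_y(\rho v)=0,\qquad \p_xv-\p_yu=0,\qquad
\frac{q^2}{2}+\frac{c^2}{\gamma-1}=\mathrm{const}.
\end{equation}
Thus $\rho$, $M$ and the pressure are functions of $q$, and $M=1$ exactly at a critical speed $c_*$. The upstream state has velocity $(u_0,0)$, density $\rho_0$, sonic speed $c_0$ and Mach number $M_0>1$. The potential and the stream function are given by $d\varphi=u\,dx+v\,dy$ and $d\psi=\rho(u\,dy-v\,dx)$. With $z=x+iy$ this reads
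\begin{equation}\label{dz}
dz=\frac{e^{i\theta}}{q}\Big(d\varphi+\frac{i}{\rho}\,d\psi\Big).
\end{equation}

Across a shock-front the tangential velocity and the normal mass flux are continuous, and the entropy condition is $\rho>\rho_0$. Write the slope of the front as $dx/dy=\tan t$, where $|t|<t_M:=\arccos(1/M_0)$. Behind it the tangential and normal velocities are $u_\tau=u_0\sin t$ and $u_n=\rho_0u_0\cos t/\rho$, where
\begin{equation}\label{rh}
u_0^2\cos^2t=\frac{2\rho^2}{\gamma-1}\,\frac{\rho^{\gamma-1}-\rho_0^{\gamma-1}}{\rho^2-\rho_0^2}.
\end{equation}
The resulting curve $(q,\theta)=P(t)=(Q(t),\Theta(t))$ is the \emph{shock polar}. It has the following properties; see \cite[\S4]{El} and the references there.
\begin{itemize}
\item[(P1)] $P$ is analytic on $[-t_M,t_M]$, $Q$ is even and $\Theta$ is odd. We have $Q'>0$ on $(0,t_M]$, $0<\Theta<\pi/2$ on $(0,t_M)$, and $P(t_M)=(u_0,0)$.
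\item[(P2)] There are $0<t_*<t_s<t_M$ such that $\Theta'>0$ on $[0,t_*)$, $\Theta'<0$ on $(t_*,t_M]$, and $Q(t_s)=c_*$.
\item[(P3)] $1-u_n^2/c^2\ge c_1(t_M-t)$ on $[0,t_M]$, for some $c_1>0$.
\end{itemize}
The assertions at the endpoint $t_M$ can be checked directly. For $e=\rho/\rho_0-1$, equation \eqref{rh} shows that $u_0^2\cos^2t-c_0^2$ and $c^2-u_n^2$ both equal $\frac{\gamma+1}{2}c_0^2e+O(e^2)$. So $e$ has a simple zero at $t_M$, and one uses $\Theta=\frac\pi2-t-\arctan(\rho_0\cot t/\rho)$. We call $\theta_{sonic}=\Theta(t_s)$ the \emph{sonic angle}.

Along a shock-front $d\varphi=u_0\,dx$ and $d\psi=\rho_0u_0\,dy$. Hence
\begin{equation}\label{shock}
(q,\theta)=P(t),\qquad d\varphi=m(t)\,d\psi,\qquad m(t):=\frac{\tan t}{\rho_0}.
\end{equation}
Conversely, suppose \eqref{shock} holds along a curve in the $(\varphi,\psi)$ plane. Then \eqref{dz} gives $dz=(\tan t+i)\,d\psi/(\rho_0u_0)$, just as for a straight shock, and the image of the curve is an admissible shock-front.

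\subsection{The Physical Problems and Main Results}

All flows below are symmetric with respect to the $x$ axis.

\subsubsection{Problem A: Bow Shocks Ahead of an Infinite Body}
We look for a body $\{x\ge f_W(y)\}$ and a flow of the following kind, with a sonic transition behind the shock.

\begin{definition}
Let $f_S<f_W$ be smooth even functions on $\R$, and let $\Omega=\{f_S(y)<x<f_W(y)\}$. A \emph{bow shock solution} is a flow that equals the upstream state for $x<f_S(y)$, is $C^1$ in $\overline\Omega$ and solves \eqref{pot} there, is tangent to the wall $x=f_W(y)$, and satisfies the jump and entropy conditions on $x=f_S(y)$.
\end{definition}

\begin{theorem}\label{thmA}
Let $\gamma>1$, $M_0>1$ and $0\le\theta_W<\theta_{sonic}$. Let $t_\infty\in(t_s,t_M]$ be given by $\Theta(t_\infty)=\theta_W$. Then there is a bow shock solution with the following properties.
\begin{itemize}
\item[(a)] The body is convex and $f_W\in C^\infty(\R)$. For some $y_0>0$ we have $f_W=0$ on $[0,y_0]$ and $f_W''>0$ on $(y_0,\infty)$. The inclination of the wall tends to $\theta_W$ as $y\to\infty$.
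\item[(b)] The function $f_S$ is analytic, $f_S''>0$, and $f_S'\to\tan t_\infty$ as $y\to\infty$.
\item[(c)] The flow is $C^\infty$ in $\overline\Omega$, and its only stagnation point is the origin.
\item[(d)] The sonic set consists of two symmetric analytic arcs, each joining the wall to the shock. The flow is subsonic in the bounded part of $\Omega$ between them and supersonic in the rest of $\Omega$.
\item[(e)] $(q,\theta)\to P(t_\infty)$ as $z\to\infty$ in $\overline\Omega\cap\{y>0\}$.
\end{itemize}
\end{theorem}

For $\theta_W>0$ the limit in (e) is the state behind the weak supersonic oblique shock. For $\theta_W=0$ it is the upstream state.

\subsubsection{Problem B: Bow Shocks Ahead of a Bounded Body}
Behind a bounded body further shocks are to be expected, so we allow weak solutions far downstream. By a weak solution we mean a bounded field that satisfies \eqref{pot} in the sense of distributions outside the body, with zero mass flux through its boundary.

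\begin{theorem}\label{thmB}
Let $\gamma>1$ and $M_0>1$. There are a compact convex body, whose boundary is $C^\infty$ except at a sharp trailing edge, a number $x_1>0$, and a weak solution in the whole exterior of the body, with the following properties.
\begin{itemize}
\item[(a)] For $x<x_1$ the body and the flow are those of Theorem \ref{thmA} with $\theta_W=0$. This half-plane contains the subsonic region and both sonic lines.
\item[(b)] For $x>x_1$ the flow is a supersonic entropy solution, with uniformly small total variation on vertical lines. It equals the upstream state for $|y|\ge Cx$, with some constant $C$.
\end{itemize}
\end{theorem}

From now on we work in $y\ge0$. We fix $t_\infty$ and a number $t_1\in(t_*,t_s)$. Constants denoted by $C$ or hidden in $O(\cdot)$ do not depend on the small parameters $\mu$ and $\delta$ introduced below.

\section{Flows behind Slowly Turning Shock-Fronts}

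\subsection{Reduction of the System}

Take $(\varphi,\psi)$ as independent variables and put $U=(q,\theta)^T$. The form \eqref{dz} is closed if and only if
\begin{equation}\label{sys}
U_\psi=N(q)U_\varphi,\qquad
N=\begin{pmatrix}0&q/\rho\\ -(1-M^2)/(\rho q)&0\end{pmatrix}.
\end{equation}
A solution of \eqref{sys} with $q>0$ gives, through \eqref{dz}, a local solution of \eqref{pot}.

Let the shock be given by $t=t(s)$, where $s=\log\psi$. By \eqref{shock} it is a curve $\varphi=\varphi_S(s)$ with $\varphi_S'=e^sm(t(s))$. We introduce coordinates $(s,\eta)$ by
\[
\varphi=\varphi_S(s),\qquad \psi=\eta e^s .
\]
The wall is $\eta=0$ and the shock is $\eta=1$. Since $\p_\psi=e^{-s}\p_\eta$ and $\p_\varphi=m^{-1}e^{-s}(\p_s-\eta\p_\eta)$, we obtain the Cauchy problem
\begin{equation}\label{cp}
U_\eta=\mathcal A(t(s),\eta,q)\,U_s,\qquad U(s,1)=P(t(s)),
\end{equation}
where $\mathcal A(t,\eta,q)=(m(t)I+\eta N(q))^{-1}N(q)$. For $q=Q(t)$ we have $\rho m=u_\tau/u_n$, and therefore
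\[
\rho^2\det(mI+\eta N)=\frac{u_\tau^2}{u_n^2}+\eta^2(1-M^2)
=(1-\eta^2)\frac{u_\tau^2}{u_n^2}+\eta^2\frac{q^2}{u_n^2}\Big(1-\frac{u_n^2}{c^2}\Big).
\]
Let $t\in[t_1,t_M)$, $\eta\in[0,1]$ and $\varepsilon=t_M-t$. By (P3) this determinant is at least a constant times $1-\eta+\varepsilon$, whether the state is subsonic or supersonic. So there are $c_2,C_0>0$ such that $\mathcal A(\tilde t,\eta,\tilde q)$ is holomorphic in $(\tilde t,\tilde q)$ and
\begin{equation}\label{Abound}
(1-\eta+\varepsilon)\,|\mathcal A(\tilde t,\eta,\tilde q)|\le C_0
\qquad\text{for }\ |\tilde t-t|+|\tilde q-Q(t)|<c_2\varepsilon .
\end{equation}

\subsection{Solution of the Cauchy Problem}

We use the following case of the Cauchy--Kovalevskaya theorem of Nirenberg and Nishida \cite{Ni}. Let $\mathcal M(\xi,\varrho,V)$ be a matrix that is continuous in $\varrho\in[0,1]$, holomorphic in $|\xi|<1$, $|V|<3K$, and bounded by $C_0$. If $R\ge R_0(C_0,K)$, then the equation $V_\varrho=R^{-1}\mathcal MV_\xi$, with holomorphic data bounded by $K$ on $|\xi|<1$ at $\varrho=0$, has a unique solution for $0\le\varrho\le1$ that is holomorphic in $|\xi|<1/2$ and bounded by $2K$.

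\begin{lemma}\label{slow}
There are positive constants $R,\mu_0,C$ with the following property. Let $t(s)\in[t_1,t_M)$ for $s\ge s_1$, and put
\[
\varepsilon(s)=t_M-t(s),\qquad \Lambda(s)=\log(1+1/\varepsilon(s)).
\]
Let $\mu\le\mu_0$. Suppose that for each $s_0\ge s_1$ the function $t$ is holomorphic in the disc $|s-s_0|<R\Lambda(s_0)$, and that
\begin{equation}\label{H}
0<t'(s_0)\Lambda(s_0)\le\mu\,\varepsilon(s_0),\qquad
\Big|\frac{t'(s)}{t'(s_0)}-1\Big|\le\mu\quad\text{in this disc}.
\end{equation}
Then \eqref{cp} has an analytic solution for $s\ge s_1$, $0\le\eta\le1$, and
\begin{equation}\label{est}
|U-P(t)|\le C\Lambda t',\qquad |U_s-t'P'(t)|\le C\mu t',\qquad |U_\eta|\le Ct'/\varepsilon .
\end{equation}
Moreover $q_s>0$, $\theta_s<0$ and $0<\theta<\pi/2$.
\end{lemma}

\begin{proof}
Fix $s_0$, and let $t_0,t_0',\varepsilon,\Lambda$ be the values at $s_0$. Put
\[
s=s_0+R\Lambda\xi,\qquad
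\varrho=\frac1\Lambda\int_\eta^1\frac{d\eta'}{1-\eta'+\varepsilon}\in[0,1],\qquad
U=P(t_0)+R\Lambda t_0'V .
\]
Then $V_\varrho=R^{-1}\mathcal MV_\xi$ with $\mathcal M=-(1-\eta+\varepsilon)\mathcal A$. Take $K=1+\max|P'|$ and $R>\max\{R_0(C_0,K),16C_0\}$.

By \eqref{H}, the data are $V(\xi,0)=P'(t_0)\xi+O(\mu)$ on $|\xi|<1$. For $|\xi|<1$ and $|V|<3K$ we have $|t-t_0|+|q-Q(t_0)|=O(\mu\varepsilon)$. So for small $\mu$, \eqref{Abound} and Cauchy's estimate give
\[
|\mathcal M|\le C_0,\qquad \mathcal M=\mathcal M_0(\varrho)+O(\mu),
\]
where $\mathcal M_0$ is the value at $\xi=0$, $V=0$. Hence $V$ exists on $|\xi|<1/2$ and $|V|\le2K$. This is the first estimate in \eqref{est}.

The function $V_0=\big(\xi I+R^{-1}\int_0^\varrho\mathcal M_0\big)P'(t_0)$ solves the equation with $\mathcal M_0$ in place of $\mathcal M$. On $|\xi|<1/4$ the difference $E=V-V_0$ satisfies
\[
E_\varrho=R^{-1}\mathcal M_0E_\xi+O(\mu),\qquad E(\xi,0)=O(\mu).
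\]
Iterate the integral form of this equation. The $k$-th term contains $k$ derivatives in $\xi$ and at least $k$ integrations in $\varrho$. By Cauchy's estimate it is at most $(8C_0/R)^kO(\mu)$ on $|\xi|<1/8$, and the remainder tends to zero in the same way. Thus $E=O(\mu)$ there, and $V_\xi(0,\varrho)=P'(t_0)+O(\mu)$. As $U_s=t_0'V_\xi$, this is the second estimate. The third follows from \eqref{cp} and \eqref{Abound}.

By the local Cauchy--Kovalevskaya theorem and its uniqueness part, applied at each $\eta$, the solutions for different $s_0$ are analytic in $(s,\eta)$ and agree where they overlap. The last assertions follow from \eqref{est}, because $Q'$ and $-\Theta'$ have positive lower bounds on $[t_1,t_M]$ and $\Lambda t'\le\mu\varepsilon$.
\end{proof}

\section{Subsonic Flows near the Nose}

\subsection{The Hodograph Equation and the Maximum Principle}

For $q<c_*$ put
\[
\omega=r(q)e^{i\theta},\qquad \log r=-\int_q^{c_*}\frac{\sqrt{1-M^2}}{q}\,dq,\qquad
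\kappa=\frac{\sqrt{1-M^2}}{\rho}.
\]
Here $r/q$ is a positive analytic function of $q^2$. So $\omega$ is an analytic coordinate on the disc of subsonic velocities, and $\kappa$ is a positive analytic radial function on $|\omega|<1$. Let $a+ib$ be any local holomorphic coordinate in the $\omega$ plane. Exchanging dependent and independent variables in \eqref{sys} gives Chaplygin's equations
\begin{equation}\label{chap}
\varphi_a=-\kappa\psi_b,\qquad \varphi_b=\kappa\psi_a,\qquad\text{hence}\qquad \dv(\kappa\nabla\psi)=0 .
\end{equation}
The Jacobian of $(\varphi,\psi)$ is $-\kappa|\nabla\psi|^2$. Wherever it does not vanish, the inverse map solves \eqref{sys}.

The subsonic part of the polar is the regular analytic arc $Z(t)=r(Q(t))e^{i\Theta(t)}$, $|t|<t_s$. We write $A=Z(0)>0$. Choose the coordinate so that the polar is $b=0$ and $a$ increases with $t$. Our domains will lie on the side $b>0$. Condition \eqref{shock} becomes
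\begin{equation}\label{obl}
\psi_b+\beta\psi_a=0\quad\text{on the polar},\qquad \beta=m/\kappa .
\end{equation}
In this section a \emph{solution} is a function that satisfies \eqref{chap} in its domain and \eqref{obl} on the polar. Solutions are analytic up to the polar \cite[Ch.~6]{Mo}. The next lemma resembles the boundary point argument of \cite{FLY}.

\begin{lemma}\label{max}
A nonconstant solution has no local extremum in the interior of its domain, and none at an interior point of the polar arc.
\end{lemma}

\begin{proof}
The first claim is the strong maximum principle. At an extremum on the polar $\psi_a=0$. Then $\psi_b=0$ by \eqref{obl}, which contradicts Hopf's lemma \cite[Lemma 3.4]{GT}.
\end{proof}

\subsection{Solutions near the Polar}

Let $\delta>0$ be small. From now on $\sigma=a+ib$ is the coordinate defined by
\begin{equation}\label{T}
\omega=Z(T(\sigma)),\qquad T(\sigma)=t_\infty-\frac{t_\infty-t_1}{1+\delta\sigma}.
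\end{equation}
Then $\omega$ is a fixed conformal function of $\delta\sigma$ on a disc $|\sigma|<c_3/\delta$. On this disc $\kappa$ is a fixed holomorphic function of $(\delta\sigma,\delta\bar\sigma)$, and $\beta$ extends as a fixed holomorphic function of $\delta\sigma$ with $1\pm i\beta\neq0$. For a real function $\psi$ put
\[
F[\psi]=\frac{\psi_a-i\psi_b}{1+i\beta(\sigma)} .
\]
Condition \eqref{obl} says that $F$ is real on $b=0$, and then $F=\psi_a$ there. Equation \eqref{chap} becomes
\begin{equation}\label{vek}
F_{\bar\sigma}=A_1F+A_2\bar F,\qquad
A_1=-\frac{\kappa_{\bar\sigma}}{2\kappa},\qquad
A_2=-\frac{\kappa_\sigma}{2\kappa}\,\frac{1-i\beta(\bar\sigma)}{1+i\beta(\sigma)} .
\end{equation}
The coefficients extend to holomorphic functions $A_j(\sigma,\tau)=O(\delta)$, with $\tau$ in place of $\bar\sigma$. Conversely, if $F$ solves \eqref{vek} in a rectangle, then $\Re((1+i\beta)F\,d\sigma)$ is closed, so $F=F[\psi]$ for some $\psi$ satisfying \eqref{chap}.

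Let $\mathcal Q=\{a'<a<a'',\ |b|<\pi/2\}$ be a rectangle in the above disc, and let $\mathcal Q^+$ be its upper half. Let $\mathcal O(\mathcal Q)$ be the space of bounded holomorphic functions on $\mathcal Q$ that are real on the real axis. Norms in this subsection are supremum norms.

\begin{lemma}\label{param}
For small $\delta$ there is a real-linear operator $\mathcal C$ on $\mathcal O(\mathcal Q)$, compatible with restriction to shorter rectangles, with the following properties.
\begin{itemize}
\item[(i)] $\mathcal Ch=F[\psi]$ for a solution $\psi$ with $\psi_a=h$ on $b=0$, and
\[
|\mathcal Ch(\sigma)-h(\sigma)|\le C\delta\max_{[\bar\sigma,\sigma]}|h| .
\]
\item[(ii)] Let $a''-a'=4$, and let $\psi$ be a solution in $\mathcal Q^+$ with bounded gradient. Then $F[\psi]=\mathcal Ch$ for a unique $h\in\mathcal O(\mathcal Q)$, and $\|h\|\le2\|F[\psi]\|$.
\end{itemize}
\end{lemma}

\begin{proof}
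(i) Put $A_j^*(\sigma,\tau)=\overline{A_j(\bar\tau,\bar\sigma)}$. On $\mathcal Q\times\mathcal Q$ consider the Volterra system
\begin{align*}
F(\sigma,\tau)&=h(\sigma)+\int_\sigma^\tau(A_1F+A_2G)(\sigma,\tau')\,d\tau',\\
G(\sigma,\tau)&=h(\tau)+\int_\tau^\sigma(A_1^*G+A_2^*F)(\sigma',\tau)\,d\sigma',
\end{align*}
with integrals along segments. The $k$-th term of the iteration is holomorphic and bounded by $(C\delta|\sigma-\tau|)^k\max_{[\sigma,\tau]}|h|/k!$. So there is a unique holomorphic solution, and uniqueness gives $G(\sigma,\tau)=\overline{F(\bar\tau,\bar\sigma)}$. Then $\mathcal Ch(\sigma):=F(\sigma,\bar\sigma)$ solves \eqref{vek}, equals $h$ on the real axis, and obeys the stated estimate.

(ii) Let $\mathcal S$ be the space of bounded solutions of \eqref{vek} in $\mathcal Q^+$ that are continuous up to $b=0$ and real there. Extend $F\in\mathcal S$ to $\tilde F$ on $\mathcal Q$ by $\tilde F(\bar\sigma)=\overline{F(\sigma)}$. The extension is continuous, so $|\bar\p\tilde F|\le C\delta\|F\|$ in the sense of distributions. Put
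\[
\mathcal PF=\tilde F-\frac1\pi\iint_{\mathcal Q}\frac{\bar\p\tilde F(\sigma')}{\sigma-\sigma'}\,da'db' .
\]
Then $\mathcal PF\in\mathcal O(\mathcal Q)$ and $\|\mathcal PF-\tilde F\|\le C\delta\|F\|$. Hence $\mathcal P$ is injective on $\mathcal S$. By (i), $\mathcal{PC}=I+O(\delta)$ is invertible on $\mathcal O(\mathcal Q)$. Given $F\in\mathcal S$, let $h=(\mathcal{PC})^{-1}\mathcal PF$. The injectivity of $\mathcal P$ gives $F=\mathcal Ch$, and the bound on $h$ follows.
\end{proof}

Fix a smooth nondecreasing function $\chi$ with $\chi=0$ on $(-\infty,0]$ and $\chi=1$ on $[1,\infty)$. Write $\chi_j=\chi(a-j)$.

\begin{lemma}\label{cousin}
Let $\mathcal Q_n=\{|a-n|<2,\ |b|<\pi/2\}$. Each $h\in\mathcal O(\mathcal Q_n)$ is a sum $h_-+h_+$, where $h_\pm$ are real on the real axis and depend linearly on $h$. The function $h_-$ is holomorphic in $\{a<n+2,\ |b|<\pi/2\}$. The function $h_+$ is holomorphic in $\{a>n-2,\ |b|<\pi/2\}$ and in the sector
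\[
\mathcal W=\{a>n+2,\ |b|<(a-n)/2\}.
\]
On these sets $|h_\pm|\le Ce^{-(a-n)^2/2}\|h\|$, with an absolute constant $C$.
\end{lemma}

\begin{proof}
Let $\hat\chi=\chi_{n-1/2}$ and
\[
J(\sigma)=\frac1\pi\iint_{\mathcal Q_n}\frac{e^{-(\sigma-\sigma')^2}}{\sigma-\sigma'}\,(h\,\bar\p\hat\chi)(\sigma')\,da'db' .
\]
Then $\bar\p J=h\,\bar\p\hat\chi$ in $\mathcal Q_n$, and $J$ is holomorphic for $|a-n|>1/2$. Take $h_-=\hat\chi h-J$ and $h_+=(1-\hat\chi)h+J$. The bound follows from $|e^{-(\sigma-\sigma')^2}|=e^{-(a-a')^2+(b-b')^2}$.
\end{proof}

\subsection{A Subsonic Solution That Can Be Continued Downstream}

Let $b_0=\operatorname{arccot}\beta(0)\in(0,\pi/2)$. For $\delta=0$ the problem \eqref{chap}, \eqref{obl} has constant coefficients, and it is solved by
\[
\psi_0=\Re\big((1+i\beta(0))e^\sigma\big)=\frac{e^a\sin(b_0-b)}{\sin b_0},\qquad
\varphi_0=\kappa_1\frac{e^a\cos(b_0-b)}{\sin b_0},
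\]
where $\kappa_1$ is the value of $\kappa$ at $\sigma=0$.

We now define the hodograph domain. Put $L=\log(1/\delta)$ and $H(a)=b_0+(\frac\pi2-b_0)\chi(a)$. Let $n\ge6$ be a number to be fixed below. For $|\sigma|\le3L$ we have
\begin{equation}\label{dir}
\frac{d\log\omega}{d\sigma}=\delta(t_\infty-t_1)\big(\lambda_1+i\Theta'(t_1)+o(1)\big)\qquad\text{as }\delta\to0,
\end{equation}
where $\lambda_1=(\log r\circ Q)'(t_1)>0$ and $\Theta'(t_1)<0$. So the curve $b=b_0$, $-2L\le a\le0$, is a graph $\theta=W(r)$ with $W'<0$, and it lies above the polar.

Extend $W$ smoothly to smaller values of $r$ so that, for some $r_0>0$, we have $W=\pi/2$ on $[0,r_0]$ and $W'<0$ for $r>r_0$, with the graph staying above the polar. This is possible because the upper half of the polar is a graph over $r$ with $\Theta<\pi/2$: take $r_0$ close to the left end of the given piece.

Let $D$ be the domain in the $\omega$ plane bounded by
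\begin{itemize}
\item the segment $[0,A]$ and the polar from $A$ to $\sigma=n+3$;
\item the graph of $W$ and the curve $b=H(a)$, $0\le a\le n+3$;
\item the segment $a=n+3$, $0\le b\le\pi/2$.
\end{itemize}
It lies in the first quadrant and in a disc $|\omega|\le r_1<1$ that is independent of small $\delta$. It ends in the channel
\[
\mathcal K=\{-L<a<n+3,\ 0<b<H(a)\}.
\]
In inequalities for $a$, points of $D$ outside $\mathcal K$ count as having $a\le-L$. Fix $b_1\in(b_0,\pi/2)$ and put
\[
\Sigma_N=\{-1\le a\le N,\ 0\le b\le\min(H(a),b_1)\}.
\]

\begin{proposition}\label{glue}
There is $n\ge6$ such that, for every $N>n+3$ and all sufficiently small $\delta$, there is a solution $\psi$ in
\[
\big(D\cap\{a<n+2\}\big)\cup\{n-2<a<N+1,\ 0<b<\pi/2\}
\]
with the following properties.
\begin{itemize}
\item[(a)] $\psi$ is smooth up to the boundary for $a<2$. It vanishes on $[0,A]$ and on the graph of $W$, and it equals $\psi_0$ on $b=H(a)$, $0\le a<2$.
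\item[(b)] $\|\psi-\psi_0\|_{C^2(\Sigma_N)}\le C\delta$, with derivatives taken in $(a,b)$.
\item[(c)] The trace $g(a)=\psi(a,0)$ extends holomorphically to $\mathcal W$, and $|g(\sigma)-e^\sigma|\le C\delta$ there.
\end{itemize}
\end{proposition}

\begin{proof}
{\sc Step 1.} \emph{The elliptic problem.} Let $\mathcal H$ be the closure in $H^1(D)$ of the smooth functions that vanish near the closure of the non-polar part of $\p D$. Give it the conformally invariant norm $\|\nabla\zeta\|_{L^2}$. Put
\[
\mathcal B(w,\zeta)=\iint_D\kappa\nabla w\cdot\nabla\zeta-\int_{\rm polar}m\,\zeta\,dw .
\]
The last integral equals $\iint_Dd(\tilde m\zeta)\wedge dw$ for a smooth extension $\tilde m$ of $m$. So $\mathcal B$ is a bounded form of conormal type with smooth coefficients. For $w$ smooth and supported in the channel,
\begin{equation}\label{parts}
\mathcal B(w,\zeta)=-\iint\dv(\kappa\nabla w)\,\zeta-\int_{b=0}\kappa\,(w_b+\beta w_a)\,\zeta\,da .
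\end{equation}
Since $m'>0$, we have
\[
\mathcal B(\zeta,\zeta)=\iint_D\kappa|\nabla\zeta|^2+\frac12\int_{\rm polar}m'\zeta^2\,dt\ge(\min_D\kappa)\,\|\zeta\|_{\mathcal H}^2 .
\]
By the Lax--Milgram theorem, each $\ell\in\mathcal H^*$ determines $\mathcal G\ell\in\mathcal H$ with $\mathcal B(\mathcal G\ell,\cdot)=\ell$ and $\|\mathcal G\ell\|\le C\|\ell\|$. Integration in $b$ from the top of the channel gives
\begin{equation}\label{poin}
\iint_{\mathcal K}\zeta^2\,da\,db+\int_{-L}^{n+3}\zeta(a,0)^2\,da\le C\|\zeta\|_{\mathcal H}^2 .
\end{equation}
These constants are independent of $n$ and of small $\delta$.

Let $\mathcal E\subset\mathcal H^*$ be the closed subspace of functionals that vanish on all $\zeta$ supported in $\{a>3\}$. For $\ell\in\mathcal E$, the function $\mathcal G\ell$ is a solution in $n-3<a<n+3$ and vanishes on $b=\pi/2$. By \eqref{poin} and local estimates up to the boundary \cite[Ch.~6]{Mo}, its $C^1$ norm on $\mathcal Q_n^+$ is at most $C\|\ell\|$.

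{\sc Step 2.} \emph{Removing the part that cannot be continued.} By Lemma \ref{param}(ii), $F[\mathcal G\ell]=\mathcal Ch$ on $\mathcal Q_n^+$, with $\|h\|\le C\|\ell\|$. Split $h=h_-+h_+$ by Lemma \ref{cousin}. Let $w_-$ be the solution in $\{1<a<n+2,\ 0<b<\pi/2\}$ with
\[
F[w_-]=\mathcal Ch_-,\qquad w_-(2,0)=0 .
\]
Let $\mathcal R\ell$ be the functional given by the right side of \eqref{parts} with $w=\chi_2w_-$. Since $w_-$ is a solution, the two integrands vanish outside $2\le a\le3$ and contain only $w_-$ and $\nabla w_-$. Thus $\mathcal R\ell\in\mathcal E$. By Lemma \ref{param}(i), Lemma \ref{cousin} and \eqref{poin},
\[
\|\mathcal R\ell\|\le Ce^{-(n-3)^2/2}\|\ell\|,
\]
with $C$ independent of $n$. We fix $n$ so that $\|\mathcal R\|\le1/2$. For test functions $\zeta$ supported in $\{a<n+2\}$ we then have
\begin{equation}\label{IR}
\mathcal B(\mathcal G\ell-\chi_2w_-,\zeta)=(\ell-\mathcal R\ell)(\zeta).
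\end{equation}

{\sc Step 3.} \emph{The exact solution.} Let $\Psi$ be the solution in $\{1<a<N+1,\ 0<b<\pi/2\}$ with $F[\Psi]=\mathcal Ce^\sigma$ and $\Psi(a,0)=e^a$. By Lemma \ref{param}(i), $\Psi-\psi_0=O(\delta)$ in $C^1$. Put
\[
\psi_{app}=\chi_{-L}\psi_0+\chi_2(\Psi-\psi_0)
\]
in $\mathcal K$, and $\psi_{app}=0$ in the rest of $D$. Let $\ell_0=-\mathcal B(\psi_{app},\cdot)$.

The integrands in \eqref{parts} for $w=\psi_{app}$ vanish for $a>3$. They are $O(e^{-L})=O(\delta)$ for $-L\le a\le-L+1$, and $O(\delta(1+|a|)e^a)$ for $-L+1\le a\le3$. So $\ell_0\in\mathcal E$ and $\|\ell_0\|\le C\delta$. Take $\ell=(I-\mathcal R)^{-1}\ell_0$, so that $\|\ell\|\le C\delta$, and define
\[
\psi=\psi_{app}+\mathcal G\ell-\chi_2w_-\qquad\text{in }D\cap\{a<n+2\}.
\]
By \eqref{IR} this is a weak solution, and it has the boundary values stated in (a). On $\mathcal Q_n^+$,
\[
F[\psi]=\mathcal C(e^\sigma+h-h_-)=\mathcal C(e^\sigma+h_+).
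\]
The right side is defined for $n-2<a<N+1$, and it continues $\psi$ to that rectangle. In particular $g'=e^\sigma+h_+$ and $g(n)=e^n+O(\delta)$. Integrating the bound for $h_+$ gives (c).

{\sc Step 4.} \emph{Regularity.} The weak solution is smooth up to the smooth parts of the boundary. Near $\omega=0$, odd reflection in both axes gives a solution in a full disc, because $\kappa$ is radial. Near $A$, odd reflection in the real axis gives a weak solution in a half-disc bounded by the polar. Indeed, $m$ is odd, so even test functions contribute nothing, while odd ones restrict to elements of $\mathcal H$. This proves (a).

Finally, $\psi-\psi_0$ is $O(\delta)$ in $H^1$ on $-2<a<N+1$. It satisfies \eqref{chap} and \eqref{obl} up to smooth errors of size $O(\delta)$, and it vanishes on $b=H(a)$ for $-2<a<2$. For $a\ge1$ the set $\Sigma_N$ stays away from the top $b=\pi/2$. So local estimates give (b).
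\end{proof}

\subsection{Invertibility of the Hodograph Map}

Assume also that $N+\log\cos b_0>2$. By (b), $\psi_b<0$ in $\Sigma_N$ and $\psi>0$ on its bottom. By (a) and (b), $\psi\le0$ on its top. Hence the zero set of $\psi$ in $\Sigma_N$ is a smooth curve $b=b_\delta(a)$, with $b_\delta=b_0$ for $a\le0$ and $b_\delta-b_0=O(\delta)$ in $C^1$. By \eqref{dir}, $d\theta/da<0$ along it. We call the graph of $W$, continued by this curve, the \emph{wall curve}.

Let $\varphi$ be given by \eqref{chap}, with $\varphi(A)=0$. Up to a constant it is $O(\delta)$-close to $\varphi_0$ in $C^2(\Sigma_N)$. So the level curve $\{\varphi=\varphi_1\}$ through $\sigma=N-1$ is close to
\[
a=N-1+\log\cos b_0-\log\cos(b_0-b).
\]
It contains an arc $\Gamma\subset\Sigma_N$ from the polar to the wall curve. Since $\nabla\psi\ne0$ is orthogonal to $\nabla\varphi$, the function $\psi$ decreases strictly to zero along $\Gamma$.

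Let $D'$ be the domain bounded by the polar, $\Gamma$, the wall curve and $[0,A]$. Let $\Gamma_0$ be the union of the last two arcs. The count of sectors in the next proof is a familiar device for critical points in the plane; cf.\ \cite{Al}.

\begin{proposition}\label{inv}
We have $\nabla\psi\ne0$ in $\overline{D'}\setminus\{0\}$, and $\psi=c_4\Im\omega^2+O(|\omega|^3)$ at $0$, with $c_4>0$. Along the polar $d\psi/dt>0$, so there $\varphi=\Phi(\psi):=\int_0^\psi m\,d\psi$. The map $(\varphi,\psi)$ is a homeomorphism of $\overline{D'}$ onto
\[
\{\psi\ge0,\ \Phi(\psi)\le\varphi\le\varphi_1\}.
\]
\end{proposition}

\begin{proof}
{\sc Step 1.} By Lemma \ref{max}, $\psi>0$ in $D'$ and on the open polar arc. By Hopf's lemma, $\nabla\psi\neq0$ on $\Gamma_0\setminus\{0,A\}$. On $\Gamma$ this is already known.

{\sc Step 2.} For $k>0$ the sets $\{\psi>k\}$ and $\{\psi<k\}$ are connected in $D'$. Indeed, take a component of the first set. By Lemma \ref{max}, the maximum of $\psi$ over its closure is attained on $\Gamma\cup\Gamma_0$, hence on $\Gamma\cap\{\psi>k\}$. This is a single arc, so it adjoins only one component. In the same way, every component of the second set adjoins the single arc $\Gamma_0\cup(\Gamma\cap\{\psi<k\})$.

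{\sc Step 3.} Suppose $\nabla\psi(\omega_0)=0$, where $\omega_0$ lies in $D'$ or on the open polar arc. Let $k=\psi(\omega_0)$. The leading Taylor term of $\psi-k$ is a harmonic polynomial of degree $j\ge2$.

At an interior point this polynomial has $2j\ge4$ sectors of alternating sign. On the polar it satisfies \eqref{obl} with $\beta$ frozen. In polar coordinates $(\varrho,\vartheta)$ centered at $\omega_0$ it is then a multiple of $\varrho^j\sin(\operatorname{arccot}\beta-j\vartheta)$, which has $j+1\ge3$ sectors of alternating sign in $0<\vartheta<\pi$.

In both cases choose two sectors of one sign with a sector of the other sign between them. By Step 2 they can be joined by an arc in $D'$ on which $\psi-k$ keeps that sign. This gives a Jordan curve in $D'\cup\{\omega_0\}$ that encloses points where $\psi-k$ has the other sign. So $\psi$ has an interior extremum, contrary to Lemma \ref{max}.

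{\sc Step 4.} Near $A$ the reflected solution changes sign only across the real axis. By the formula in Step 3, its leading term has degree $j=1$, so $\nabla\psi(A)\ne0$. At $0$ the leading term is harmonic, vanishes on both axes and is nonnegative in the first quadrant. So it is $c_4\Im\omega^2$ with $c_4>0$.

{\sc Step 5.} On the polar $\nabla\psi=\psi_a\,(1,-\beta)$. Hence $d\psi/dt\ne0$, and it is positive. By \eqref{chap} and Hopf's lemma, $\varphi$ increases strictly along $\Gamma_0$ from $A$ to $\Gamma$. Therefore $(\varphi,\psi)$ maps $\p D'$ bijectively onto the boundary of the stated set. Its Jacobian is negative in $D'$, so the degree of the map shows that it is a homeomorphism onto that set.
\end{proof}

\section{Existence of Bow Shocks with Sonic Lines}

\subsection{Infinite Body: Proof of Theorem \ref{thmA}}

{\sc Step 1.} \emph{The downstream flow.} Let $R$ and $n$ be given by Lemma \ref{slow} and Proposition \ref{glue}. Put $C_1=\log(1+1/(t_\infty-t_1))$. Fix $s_1>n+2-\log\cos b_0$ so large that, for each $s_0\ge s_1$, the disc with center $s_0$ and radius
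\[
R\big(C_1+\log(2+s_0)\big)+3
\]
lies in $\mathcal W$. Take $N=s_1+3$, and then let $\delta$ be small.

By Proposition \ref{glue}(c),
\[
s=\sigma+\log\big(e^{-\sigma}g(\sigma)\big)=\sigma+O(\delta)\qquad\text{in }\mathcal W,
\]
and $e^s=g(\sigma)$. By Rouch\'e's theorem this function has a holomorphic inverse $\sigma(s)$ at all points whose distance from $\p\mathcal W$ is at least $3$. It satisfies $\sigma(s)=s+O(\delta)$ and $\sigma'(s)=1+O(\delta)$. Put $t(s)=T(\sigma(s))$. For real $s\ge s_1$, \eqref{T} gives
\[
\varepsilon\ge t_\infty-t=\frac{t_\infty-t_1}{1+\delta\sigma},\qquad
\Lambda\le C_1+\log(1+\delta\sigma),\qquad
t'=\frac{\delta(t_\infty-t_1)\sigma'}{(1+\delta\sigma)^2}.
\]
So $t$ is holomorphic in the discs required by Lemma \ref{slow}. Since $\Lambda/(1+\delta\sigma)$ is bounded, \eqref{H} holds with $\mu=O(\delta)$. The lemma gives a solution $U$ of \eqref{sys} for $s\ge s_1$, $0\le\eta\le1$. As $s\to\infty$ we have $\Lambda t'\to0$, and hence $U\to P(t_\infty)$ uniformly in $\eta$.

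{\sc Step 2.} \emph{Matching.} The function $t(s)$ continues the relation between $t$ and $\psi$ on the polar in Proposition \ref{inv}. So $t$ is an analytic function of $\psi\in[0,\infty)$ with positive derivative, it extends to an odd analytic function, and it tends to $t_\infty$. Thus $\Phi$ is defined on $[0,\infty)$. Put
\[
\Pi=\{\psi\ge0,\ \varphi\ge\Phi(\psi)\}.
\]
Inverting the map of Proposition \ref{inv} gives a subsonic solution of \eqref{sys} on $\Pi\cap\{\varphi\le\varphi_1\}$. It is smooth up to the boundary except at one point $(\varphi_O,0)$, the image of $\omega=0$.

The line $\varphi=\varphi_1$ is $s=s_2$, where $s_2=\log g(N-1)>s_1+1$. On $s_1<s<s_2$ this solution and that of Step 1 are analytic for $0<\eta\le1$, and both solve the Cauchy problem \eqref{cp}. Hence they coincide there. We obtain a solution $U$ on all of $\Pi$. It satisfies \eqref{shock} on $\varphi=\Phi(\psi)$, and $0\le\theta\le\pi/2$.

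{\sc Step 3.} \emph{The stagnation point.} Define $z$ by \eqref{dz}. Near $\omega=0$ we use the reflected solution. Since $\kappa=1/\rho$ at $\omega=0$, Proposition \ref{inv} and \eqref{chap} give
\[
dz=-c_5\,d\bar\omega+O(|\omega|),\qquad c_5>0 .
\]
So $z$ is a $C^1$ diffeomorphism of a full neighborhood of $\omega=0$. The velocity is then a $C^1$ subsonic solution of \eqref{pot} near the image point, and is analytic there. We take this point as the origin. In particular $z$ is continuous on $\Pi$.

{\sc Step 4.} \emph{The map $z$ is injective.} Write $X+iY=e^{-i\pi/4}z$. By \eqref{dz},
\[
X_\varphi=\frac{\cos(\theta-\pi/4)}{q}\ge\mathrm{const}>0 .
\]
On the shock $X=X_S(\psi)$, with $X_S'=(1+\tan t)/(\sqrt2\rho_0u_0)\ge\mathrm{const}>0$. Hence $(X,\psi)$ maps $\Pi$ homeomorphically onto $\{\psi\ge0,\ X\ge X_S(\psi)\}$. The sections $X=\mathrm{const}$ of this set are intervals, and on them
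\[
\frac{\p Y}{\p\psi}=\frac{1}{\rho q\cos(\theta-\pi/4)}>0 .
\]
So $z$ is a homeomorphism of $\Pi$ onto the closed region between the images of $\psi=0$ and $\varphi=\Phi(\psi)$. It is a local diffeomorphism away from $(\varphi_O,0)$.

{\sc Step 5.} \emph{The shock and the body.} By \S2.1, the image of $\varphi=\Phi(\psi)$ is an admissible shock-front $x=f_S(y)$, with $y=\psi/(\rho_0u_0)$ and $f_S'=\tan t$. Step 2 gives (b).

On $\psi=0$ we have $dz=e^{i\theta}d\varphi/q$. For $0\le\varphi\le\varphi_O$ the angle is zero, and the image is the segment of the axis from $f_S(0)<0$ to the origin. For $\varphi>\varphi_O$ the angle equals $\pi/2$ on an initial interval. After that it decreases smoothly to $\theta_W$, with negative derivative. This holds on the wall curve by construction, and for $s\ge s_1$ by Lemma \ref{slow}.

If $\theta_W=0$, then \eqref{est} gives $\theta\ge\mathrm{const}/s$ for large $s$, while $|dz|\ge\mathrm{const}\cdot e^sds$. So in all cases $y\to\infty$ along the wall. The wall is therefore a graph $x=f_W(y)$ as in (a), and the flow is tangent to it. By Step 4, $f_S<f_W$ and $z(\Pi)=\overline\Omega\cap\{y\ge0\}$.

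Now reflect in the $x$ axis. The resulting flow is smooth across the axis, because the hodograph solution extends oddly across $[0,A]$. Together with Step 3 this proves (c). Property (e) was shown in Step 1.

{\sc Step 6.} \emph{The sonic line.} The flow is subsonic for $\varphi\le\varphi_1$, since there $|\omega|<1$. For $s\ge s_2$ we have $q_s>0$ and $q\to Q(t_\infty)>c_*$. So for each $\eta\in[0,1]$ there is exactly one $s=s_*(\eta)$ with $q=c_*$. The function $s_*$ is analytic by the implicit function theorem. This gives (d) and completes the proof of Theorem \ref{thmA}.

\begin{remark}
Along the shock, $(t_\infty-t)\log y\to(t_\infty-t_1)/\delta$. So different values of $\delta$ give flows that are not related by scaling, and Theorem \ref{thmA} has a continuum of solutions.
\end{remark}

\subsection{Bounded Body: Proof of Theorem \ref{thmB}}

Near the state $(u_0,0)$, system \eqref{pot} reads
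\[
\p_x(\rho u,\,v)+\p_y(\rho v,\,-u)=0 .
\]
With $x$ as time it is strictly hyperbolic and genuinely nonlinear. At $(u_0,0)$ its characteristic speeds are $\pm(M_0^2-1)^{-1/2}$, and the differential of $v/u$ does not vanish on either eigenvector. So a wall of small slope is non-characteristic, and the slip condition determines the one incoming wave.

The theorem of D. Amadori \cite{Am} on initial-boundary value problems (see also \cite{DM}, and \cite{Zh} for this system) therefore gives the following. There is $e_0>0$ with this property. Let $y=Y(x)$, $x\ge x_1$, be a Lipschitz wall, and let data $(u,v)$ be given on $\{x=x_1,\ y>Y(x_1)\}$, such that
\begin{equation}\label{small}
e:=\sup|Y'|+\mathrm{TV}(Y')+\sup|(u,v)-(u_0,0)|+\mathrm{TV}(u,v)\le e_0 .
\end{equation}
Then there is an entropy solution in $\{x>x_1,\ y>Y(x)\}$ that takes these data and satisfies $v/u=Y'$ almost everywhere on the wall. On each vertical line its total variation and its distance from $(u_0,0)$ are $O(e)$. Its waves travel with bounded speed.

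{\sc Step 1.} Take the flow of Theorem \ref{thmA} with $\theta_W=0$. For large $x_1$, the line $x=x_1$ meets $\overline\Omega\cap\{y>0\}$ in a segment from the wall to the shock. On this segment $s\to\infty$ uniformly as $x_1\to\infty$, and
\[
ds=e^{-s}\frac vm\,dy,\qquad d\eta=e^{-s}\Big(\rho u-\frac{\eta v}{m}\Big)dy .
\]
Since $v\to0$, the coordinate $\eta$ increases along the segment and $|ds|\le C\,d\eta$. By \eqref{est},
\[
|U_s|+|U_\eta|\le Ct'/\varepsilon\to0\qquad\text{as }s\to\infty .
\]
So the total variation of the velocity on the segment tends to zero as $x_1\to\infty$. By Theorem \ref{thmA}(e), so do its distance from $(u_0,0)$, its jump at the shock, and the slope $e_1>0$ of the wall at $x_1$.

{\sc Step 2.} Continue the wall beyond $x_1$ as a smooth concave graph $y=Y(x)$, whose slope decreases from $e_1$ to $-e_1$ and then stays constant. Choose the graph so that it reaches $y=0$, at some $x=x_2$, with slope $-e_1$. Put $Y=0$ for $x>x_2$. Then $\mathrm{TV}(Y')=3e_1$.

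For large $x_1$ condition \eqref{small} holds, and the sonic lines lie in $x<x_1$. Use the flow of Theorem \ref{thmA} for $x<x_1$ and the entropy solution for $x>x_1$, and reflect in the $x$ axis. The traces agree on $x=x_1$, and $v=0$ on the axis behind the body. Hence the result is a weak solution in the whole exterior of the body.

The body is compact and convex, and its boundary is smooth except at $(x_2,0)$. Properties (a) and (b) hold by construction and by the bounded speed of the waves. This proves Theorem \ref{thmB}.

\begin{remark}
Beyond $x_1$ any Lipschitz wall that satisfies \eqref{small} may be prescribed. The front part of the body, on the other hand, is an output of the construction, and we make no claim of uniqueness or stability. The restriction to potential flow is essential in \S4: with variable entropy the hodograph equation is nonlinear, and the superposition in Proposition \ref{glue} is not available.
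\end{remark}

\begin{thebibliography}{99}

\bibitem{Al}
Alessandrini, G. Critical points of solutions of elliptic equations in two variables. \emph{Ann. Scuola Norm. Sup. Pisa Cl. Sci.} (4) \textbf{14} (1987), 229--256.

\bibitem{Am}
Amadori, D. Initial-boundary value problems for nonlinear systems of conservation laws. \emph{NoDEA Nonlinear Differential Equations Appl.} \textbf{4} (1997), 1--42.

\bibitem{BX}
Bae, M.; Xiang, W. Detached shock past a blunt body. arXiv:1909.13281.

\bibitem{Bu}
Busemann, A. A review of analytical methods for the treatment of flows with detached shocks. NACA Technical Note 1858, 1949.

\bibitem{CCF}
Chen, G.-Q.; Chen, J.; Feldman, M. Stability and asymptotic behavior of transonic flows past wedges for the full Euler equations. \emph{Interfaces Free Bound.} \textbf{19} (2017), 591--626.

\bibitem{CCJ}
Chen, J.; Christoforou, C.; Jegdi\'c, K. Existence and uniqueness analysis of a detached shock problem for the potential flow. \emph{Nonlinear Anal.} \textbf{74} (2011), 705--720.

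\bibitem{DM}
Donadello, C.; Marson, A. Stability of front tracking solutions to the initial and boundary value problem for systems of conservation laws. \emph{NoDEA Nonlinear Differential Equations Appl.} \textbf{14} (2007), 569--592.

\bibitem{El}
Elling, V. W. Weak-type bow shocks. arXiv:2611.28698.

\bibitem{FLY}
Fang, B.; Liu, L.; Yuan, H. Global uniqueness of steady transonic shocks in two-dimensional compressible Euler flows. arXiv:1004.2002.

\bibitem{Ga}
Garabedian, P. R. Numerical construction of detached shock waves. \emph{J. Math. and Phys.} \textbf{36} (1957), 192--205.

\bibitem{GT}
Gilbarg, D.; Trudinger, N. S. \emph{Elliptic Partial Differential Equations of Second Order.} Springer, Berlin, 2001.

\bibitem{Gu}
Guderley, K. G. \emph{The Theory of Transonic Flow.} Pergamon Press, Oxford, 1962.

\bibitem{HQ}
Hu, D.; Qu, A. Hypersonic flow onto a large curved wedge and the dissipation of shock wave. arXiv:2409.10059.

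\bibitem{La}
Lai, G. Stability of oblique sonic shocks in steady supersonic potential flow past a wedge. arXiv:2609.30666.

\bibitem{Le}
Lewy, H. On the reflection laws of second order differential equations in two independent variables. \emph{Bull. Amer. Math. Soc.} \textbf{65} (1959), 37--58.

\bibitem{LQ}
Li, Q.; Qian, M. Reconstruction of a wedge and post-shock flow from a prescribed leading shock. arXiv:2609.30002.

\bibitem{Mo}
Morrey, C. B., Jr. \emph{Multiple Integrals in the Calculus of Variations.} Springer, New York, 1966.

\bibitem{Ni}
Nishida, T. A note on a theorem of Nirenberg. \emph{J. Differential Geom.} \textbf{12} (1977), 629--633.

\bibitem{Ve}
Vekua, I. N. \emph{New Methods for Solving Elliptic Equations.} North-Holland, Amsterdam, 1967.

\bibitem{Zh}
Zhang, Y. Global existence of steady supersonic potential flow past a curved wedge with a piecewise smooth boundary. \emph{SIAM J. Math. Anal.} \textbf{31} (1999), 166--183.

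\end{thebibliography}
\end{document}
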